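\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{assumption}[equation]{Assumption}
\newtheorem{remark}[equation]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\Mbar}{\overline{\mathcal M}}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Sym}{Sym}
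\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Symplectic product decompositions of Fano manifolds are algebraic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Fano manifold which is symplectic deformation equivalent to a product of two closed symplectic manifolds is isomorphic to a product of two Fano manifolds, homotopy equivalent to the given factors.
When the anticanonical bundle is globally generated, a homotopy equivalence with a product of two spaces already gives the same conclusion.
For this second result we extend Kawamata's description of fourfold flips to all even dimensions, for seminormal fibers: if a birational Mori contraction of a smooth $2k$-fold has an exceptional locus of dimension at most $k$ with seminormal components, then this locus is a disjoint union of copies of $\PP^k$ with normal bundle $\cO(-1)^{\oplus k}$.
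The main step shows that the contracted lines are unobstructed, by deforming them with a prescribed pole at a general point.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivations}
A classical theme, going back to Hirzebruch-Kodaira \cite{HK}, is to recover the complex structure of a Fano manifold from softer data.
One of the first things to recover is a decomposition as a product.
Suppose that a Fano manifold splits as a symplectic manifold, or only as a homotopy type.
Does it split as a variety?

Two surfaces show what a positive answer has to use.
The Hirzebruch surface $\mathbb F_2$ is a deformation of $\PP^1\times\PP^1$ and has nef and big anticanonical class, so ampleness is needed.
The Fano surface $\mathbb F_1$ has the rational cohomology ring of $\PP^1\times\PP^1$, so Hodge theory with rational coefficients is not enough.

The closest earlier results assume algebraic structure on both sides.
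Q.~Li \cite{Li} proved that a Fano manifold which is a limit of products in a smooth family is again a product.
This builds on Wi\'sniewski's theorem \cite{W2} that the nef cone is constant in smooth families of Fano manifolds, whose proof detects extremal contractions by the failure of the hard Lefschetz theorem.
For two toric Fano manifolds, a symplectomorphism implies an isomorphism \cite{Tor}.
In another direction, tensor decompositions of cohomology algebras of K\"ahler manifolds were studied by Looijenga-Lunts \cite{LL} and Voisin \cite{V}.

The contractions that hard Lefschetz does not see are the semismall ones \cite{dCM}.
The basic case is a Mori contraction of a smooth $2k$-fold with $k$-dimensional exceptional locus.
For $k=1$ it contracts $(-1)$-curves.
For $k=2$, Kawamata \cite{K1} proved that a small elementary contraction contracts disjoint planes with normal bundle $\cO(-1)^{\oplus 2}$.
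In higher dimensions, smooth fibers were studied by Zhang \cite{Z} and conormal sheaves of fibers by Andreatta-Wi\'sniewski \cite{AW}.
The normalizations of the fiber components are projective spaces, by Cho-Miyaoka-Shepherd-Barron \cite{CMS} and H\"oring-Novelli \cite{HN}.

\medskip

Here we answer the symplectic question in all dimensions (Theorem~\ref{thm:intro-symplectic}).
We then determine the semismall Mori contractions with seminormal fiber components (Theorem~\ref{thm:intro-flip}), and deduce a positive answer to the homotopy question under an additional hypothesis (Theorem~\ref{thm:intro-homotopy}).

\subsection{Main results}
We work over $\C$.
Let $X$ be a Fano manifold, and let $X\simeq M_1\times M_2$ be a homotopy equivalence with a product of two CW complexes.

\begin{definition}
The decomposition is \emph{algebraic} if there is an isomorphism $X\cong X_1\times X_2$ with a product of Fano manifolds such that, for $i=1,2$, the inclusion of a slice $X_i\to X$ followed by $X\to M_i$ is a homotopy equivalence.
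\end{definition}

\subsubsection{Symplectic decompositions are algebraic}
Two symplectic manifolds are \emph{deformation equivalent} if, after a diffeomorphism, their forms are joined by a path of symplectic forms.

\begin{theorem}[Theorem~\ref{thm:symplectic}]\label{thm:intro-symplectic}
Let $X$ be a Fano manifold with a K\"ahler form.
If $X$ is deformation equivalent to a product $(M_1,\sigma_1)\times(M_2,\sigma_2)$ of closed symplectic manifolds, then this decomposition is algebraic.
\end{theorem}

The factors are not assumed to be K\"ahler or monotone.
The fibers of a smooth projective family are deformation equivalent, so this contains the splitting theorem of \cite{Li}.

For the proof, we write an ample class as $\omega_1+\omega_2$ according to the K\"unneth formula.
If both summands are nef, they define a finite morphism to a product, and integrality of Todd numbers shows that it has degree one (Proposition~\ref{prop:criterion}).
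Otherwise the classes $\omega_1+s\omega_2$ leave the ample cone while still satisfying hard Lefschetz, which gives a semismall contraction (Proposition~\ref{prop:wall}).
Its lines produce a nonzero Gromov-Witten invariant in a class where the product formula forces vanishing.
The use of these invariants to detect extremal rays goes back to Ruan \cite{R}.

\subsubsection{Semismall contractions and homotopy decompositions}
A homotopy equivalence does not preserve Gromov-Witten invariants, so we need to understand the contraction itself.

\begin{theorem}[Theorem~\ref{thm:flip}]\label{thm:intro-flip}
Let $Y$ be a smooth projective variety of dimension $2k$, and let $\pi\colon Y\to V$ be a birational morphism to a normal projective variety such that $-K_Y$ is $\pi$-ample and $\dim\Exc(\pi)\leq k$.
Assume that the irreducible components of $\Exc(\pi)$ are seminormal, or that $-K_Y$ is globally generated on each of them.
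Then $\Exc(\pi)$ is a disjoint union of copies of $\PP^k$ with normal bundle $\cO(-1)^{\oplus k}$.
\end{theorem}

No positivity of the conormal sheaf is assumed, and the difficulty is that the scheme of lines could be everywhere non-reduced.
We deform all lines through a general point at once, by giving them a pole of size $s$ at that point.
If one line is obstructed, the lines move at a rate $s^{\lambda}$ with $\lambda\leq 1/2$.
The leading terms form a multivalued section of the normal sheaf twisted by $\cO(\lambda)$ (Lemma~\ref{lem:leading}).
Since degrees on a line are integers, these terms span a subsheaf of nonnegative degree.
Such a subsheaf is excluded by Nakano vanishing for semismall maps (Lemma~\ref{lem:negative}).

\begin{theorem}[Theorem~\ref{thm:homotopy}]\label{thm:intro-homotopy}
Let $X$ be a Fano manifold.
Assume that $-K_X$ is globally generated, or that the irreducible components of the fibers of the small extremal contractions of $X$ are seminormal.
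Then every homotopy decomposition $X\simeq M_1\times M_2$ is algebraic.
\end{theorem}

Indeed, Theorem~\ref{thm:intro-flip} provides an intersection number equal to $\pm1$, while the Hodge-Riemann relations write it as a sum of at least two nonzero integers of the same sign (Proposition~\ref{prop:obstruction}).

\subsection{Future directions}
\begin{enumerate}[wide]
\item We have not been able to remove the hypothesis from Theorems~\ref{thm:intro-flip} and~\ref{thm:intro-homotopy}.
The only case left open by the proof is that of a fiber component whose normalization is ramified along a divisor.
\item In Theorem~\ref{thm:intro-symplectic} we identify $X_i$ with $M_i$ only up to homotopy.
It is natural to ask when the two are deformation equivalent.
\end{enumerate}

\section{Hodge theory of a homotopy decomposition}\label{sec:hodge}

Fix a Fano manifold $X$ of dimension $n$ and a homotopy equivalence $X\simeq M_1\times M_2$.
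Since $X$ is simply connected, so are the $M_i$, and their homology is finitely generated.
Put $A=H^*(M_1,\R)$ and $B=H^*(M_2,\R)$, so that $H^*(X,\R)=A\otimes B$.
We call $A^a\otimes B^b$ the part of \emph{bidegree} $(a,b)$.
The space $H^2(X,\R)=A^2\oplus B^2$ is spanned by divisor classes.
By the K\"unneth formula, the bihomogeneous components of an integral class are integral.

We first show that the bigrading is compatible with Hodge theory.
We then derive a numerical obstruction, and a criterion for the decomposition to be algebraic.

\subsection{Lefschetz operators}
Let $\omega=\omega_1+\omega_2$ be an ample class, with $\omega_1\in A^2$ and $\omega_2\in B^2$.
For $s>0$ put $\omega(s)=\omega_1+s\omega_2$.
The next lemma is close to results of \cite{LL,V}.

\begin{lemma}\label{lem:lefschetz}
The top degrees of $A$ and $B$ are even numbers $2n_1$ and $2n_2$ with $n_1+n_2=n$, and $\omega_1$, $\omega_2$ satisfy hard Lefschetz on $A$, $B$ respectively.
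Each $A^a\otimes B^b$ is a real Hodge substructure.
Every class $\omega(s)$ satisfies hard Lefschetz and the Hodge-Riemann relations on $H^*(X,\R)$.
\end{lemma}

\begin{proof}
Decompose $A$ into cyclic graded $\R[\omega_1]$-modules, and $B$ into cyclic graded $\R[\omega_2]$-modules.
Define the center of such a module as the average of its lowest and highest degrees.
By the Clebsch-Gordan rule, the tensor product of two of them with centers $c_1$ and $c_2$ is a sum of cyclic $\R[\omega]$-modules with center $c_1+c_2$.
Hard Lefschetz for $\omega$ says that $c_1+c_2=n$ in all cases.
Hence all summands of $A$ have the same center $n_1$, and all summands of $B$ have the same center $n_2$.
The summands starting in degree $0$ show that these centers are integers, which gives the first assertion.

We obtain $\mathfrak{sl}_2$-triples $(\omega_i,\theta_i,\Lambda_i)$ on the two factors, where $\theta_i$ acts in degree $j$ by $j-n_i$.
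Their sum is the usual triple $(\omega,\theta,\Lambda)$, because a triple is determined by its first two members.
Thus $\theta_2=[\omega_2,\Lambda]$.
As $\omega_2$ has Hodge type $(1,1)$ and $\Lambda$ has type $(-1,-1)$, the operator $\theta_2$ preserves the Hodge decomposition.
This gives the second assertion.

Let $\varphi_s$ act on $A\otimes B^b$ by $s^{b/2}$.
It is an algebra automorphism which preserves the Hodge decomposition, multiplies the top class by a positive number, and sends $\omega$ to $\omega(s)$.
The last assertion follows.
\end{proof}

\subsection{An integrality obstruction}

\begin{proposition}\label{prop:obstruction}
Let $L=\omega(s)$, let $1\leq k\leq n/2$, and put $m=n-2k$.
Let $\varepsilon\in H^{2k}(X,\R)$ and $\phi\in H^{2n-2k}(X,\R)$ be integral classes such that $\varepsilon$ has type $(k,k)$ and
\[
L^m\varepsilon=c\,\phi\ \text{ with } c>0,\qquad L\phi=0,\qquad \omega\phi\neq0 .
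\]
Then $\big|\int_X\varepsilon\phi\big|\geq2$.
\end{proposition}

\begin{proof}
Let $\Lambda_L=\Lambda_1+s^{-1}\Lambda_2$, and let $w=e^{L}e^{-\Lambda_L}e^{L}$ be the Weyl element.
If $u$ is $L$-primitive of degree $n-l$, then
\[
w\Big(\frac{L^ru}{r!}\Big)=(-1)^r\frac{L^{l-r}u}{(l-r)!}.
\]
Write a real class $\alpha\neq0$ of type $(k,k)$ as $\sum_r L^ru_r$, with $u_r$ primitive of type $(k-r,k-r)$.
The Hodge-Riemann relations give
\begin{equation}\label{eq:definite}
(-1)^k\int_X\alpha\, w(\alpha)>0 .
\end{equation}
Moreover $w$ is the tensor product of the Weyl elements of $\omega_1$ and $s\omega_2$, so it sends bidegree $(a,b)$ to bidegree $(2n_1-a,2n_2-b)$.

The class $\varepsilon$ is primitive, since $L^{m+1}\varepsilon=0$.
Hence $w(\varepsilon)=c\,\phi/m!$.
Let $\varepsilon_1,\dots,\varepsilon_N$ be the nonzero bihomogeneous components of $\varepsilon$.
They are integral, and of type $(k,k)$ by Lemma~\ref{lem:lefschetz}.
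Comparing bidegrees, we find
\[
\frac{c}{m!}\int_X\varepsilon_j\phi=\int_X\varepsilon_j\,w(\varepsilon)=\int_X\varepsilon_j\,w(\varepsilon_j).
\]
By \eqref{eq:definite}, each $(-1)^k\int_X\varepsilon_j\phi$ is a positive integer, so $|\int_X\varepsilon\phi|\geq N$.

If $N=1$, then $\phi$ is bihomogeneous.
The two terms of $\omega_1\phi+s\omega_2\phi=0$ then have different bidegrees and vanish separately, which contradicts $\omega\phi\neq0$.
\end{proof}

\subsection{A splitting criterion}

\begin{proposition}\label{prop:criterion}
Suppose that $\omega_1$ and $\omega_2$ are nef for some rational ample class $\omega$.
Then the decomposition is algebraic.
\end{proposition}

\begin{proof}
We begin with the topology of the factors.
For any field $\Bbbk$, the algebra $H^*(M_1,\Bbbk)\otimes H^*(M_2,\Bbbk)$ satisfies Poincar\'e duality, that is, its socle is one-dimensional.
The same therefore holds for each factor.
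The top degrees of the factors add up to $2n$ and are at least $2n_1$ and $2n_2$, so they are equal to $2n_1$ and $2n_2$.
It follows that $H^{2n_i}(M_i,\Z)=\Z a_i$ is infinite cyclic, and that the cohomology of $M_i$ vanishes in higher degrees for all coefficients.
By obstruction theory, $a_i$ is pulled back from a sphere $S^{2n_i}$.
By Bott periodicity, it is the Chern character of a class in topological $K$-theory.
The integrality theorem of Atiyah-Hirzebruch \cite{AH} now gives
\begin{equation}\label{eq:todd}
\int_Xa_i\td(X)\in\Z .
\end{equation}

By the base point free theorem, $\omega_i$ is the pullback of an ample class under a surjective morphism $f_i\colon X\to X_i$ with connected fibers, where $X_i$ is normal and projective.
Lemma~\ref{lem:lefschetz} gives $\dim X_i=n_i$.
A general fiber $G_i$ of $f_i$ is a Fano manifold with trivial normal bundle.
Its class is integral and proportional to $\omega_i^{n_i}$, so $[G_i]=m_ia_i$ with $m_i\in\Z$.
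We have
\[
1=\chi(G_i,\cO_{G_i})=m_i\int_Xa_i\td(X),
\]
and \eqref{eq:todd} forces $m_i=\pm1$.

The morphism $(f_1,f_2)\colon X\to X_1\times X_2$ is finite, because $\omega$ is ample.
Its degree is $[G_1]\cdot[G_2]=|\int_Xa_1a_2|=1$.
The target is normal, so this morphism is an isomorphism.
In particular the $X_i$ are Fano manifolds.

The slice $X_1=G_2$ satisfies $\int_{X_1}a_1=\pm1$.
So for every field $\Bbbk$, the map $H^*(M_1,\Bbbk)\to H^*(X_1,\Bbbk)$ is nonzero on the socle, hence injective.
The same holds for the second factor.
The two K\"unneth formulas for $H^*(X,\Bbbk)$ show that both maps are bijective.
All the spaces are simply connected, so $X_i\to M_i$ is a homotopy equivalence by Whitehead's theorem.
\end{proof}

\section{Semismall Mori contractions}\label{sec:flip}

Throughout this section, $Y$ is a smooth projective variety of dimension $2k$, and $\pi\colon Y\to V$ is a birational morphism to a normal projective variety such that $-K_Y$ is $\pi$-ample and $\dim\Exc(\pi)\leq k$.

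In \S\ref{subsec:lines} we recall the structure of the normalized components and bound the subsheaves of their normal sheaves.
In \S\ref{subsec:twisted} we introduce twisted lines, which we use in \S\ref{subsec:unobstructed} to prove that lines are unobstructed.
The structure theorem follows in \S\ref{subsec:structure}.

\subsection{Lines and the normal sheaf}\label{subsec:lines}
We use the following theorem of \cite{CMS} (see also \cite{HN}).
Suppose that a normal projective variety carries a proper irreducible maximal family of irreducible reduced rational curves, such that two general points lie on a member.
Then the variety is a projective space and the curves are its lines.

\begin{lemma}\label{lem:normalization}
Every irreducible component $F$ of $\Exc(\pi)$ is contracted to a point.
Its normalization is a morphism $\nu\colon\PP^k\to F\subset Y$ with $\nu^*\cO(-K_Y)=\cO(1)$.
\end{lemma}

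\begin{proof}
By \cite[Theorem 1]{K2}, the variety $F$ is covered by contracted rational curves.
Choose a component of the space of rational curves of $Y$ consisting of such curves and covering $F$, of minimal anticanonical degree $d$.
It has dimension at least $d+2k-3$.
The members through a general point of $F$ thus form a family of dimension at least $d+2k-2-\dim F$.
This family is proper by minimality, so bend-and-break bounds its dimension by $\dim F-1$ (see \cite[II.5, IV.2]{Ko}).
Therefore $2\dim F\geq d+2k-1$, which gives $\dim F=k$ and $d=1$.
The whole family is then proper, and two general points of $F$ lie on a member.
We conclude by applying the theorem above to the normalization of $F$.
\end{proof}

\begin{assumption}\label{ass:unramified}
If $k\geq2$, then for every component $F$ the morphism $\nu\colon\PP^k\to Y$ is an immersion outside a closed subset of codimension at least two.
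\end{assumption}

\begin{remark}\label{rem:assumption}
The assumption holds in the two cases of Theorem~\ref{thm:intro-flip}.
\begin{enumerate}[wide]
\item A seminormal complex variety has smooth branches in codimension one, so its normalization is unramified there.
\item If $-K_Y|_F$ is globally generated, its sections pull back to a base point free subsystem of $|\cO(1)|$, which must be complete.
They define a left inverse of $\nu\colon\PP^k\to F$, so $\nu$ is an embedding.
\end{enumerate}
\end{remark}

Until the end of \S\ref{subsec:unobstructed} we suppose that $k\geq2$ and that Assumption~\ref{ass:unramified} holds, and we fix a component $F$.
Write $P=\PP^k$, let $U\subset P$ be the open set where $\nu$ is an immersion, and let $Q$ be the cokernel of $d\nu\colon T_P\to\nu^*T_Y$.
It is locally free of rank $k$ on $U$.
The degree of a coherent sheaf on $U$ means its degree on a general line.

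\begin{lemma}\label{lem:negative}
Every nonzero coherent subsheaf of $Q|_U$ has negative degree.
\end{lemma}

\begin{proof}
The morphism $\pi$ is semismall by Lemma~\ref{lem:normalization}.
The Kodaira-Akizuki-Nakano theorem for semismall maps (\cite{EV}, see \cite[\S2.1]{dCM}) states that
\[
H^j(Y,\Omega_Y^p\otimes\pi^*H)=0\quad\text{for $p+j>2k$ and $H$ ample on $V$.}
\]
Taking $H$ sufficiently ample, we get $R^k\pi_*\Omega_Y^p=0$ for $p>k$.
The functor $R^k\pi_*$ is right exact, and the cokernel of $\Omega^p_Y\to\nu_*\nu^*\Omega^p_Y$ is supported in dimension less than $k$.
Hence $H^k(P,\nu^*\Omega_Y^p)=0$.
By Serre duality,
\begin{equation}\label{eq:nakano}
H^0\big(P,\textstyle\bigwedge^p\nu^*T_Y\otimes K_P\big)=0\qquad(p>k).
\end{equation}
On $U$, wedging with $\det T_P$ embeds $\bigwedge^rQ$ into $\bigwedge^{k+r}\nu^*T_Y\otimes K_P$.
A subsheaf of $Q|_U$ of rank $r\geq1$ and degree $b\geq0$ gives a nonzero map $\cO(b)\to\bigwedge^rQ$ on $U$, hence a nonzero section of $\bigwedge^rQ$.
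As $P\setminus U$ has codimension at least two, this contradicts \eqref{eq:nakano}.
\end{proof}

\subsection{Twisted lines}\label{subsec:twisted}
Fix a general point $x=[e]\in P$, where $e\in\C^{k+1}$.
Then $\nu$ identifies a neighborhood of $x$ with a neighborhood of $\nu(x)$ in $\Exc(\pi)$.
Choose holomorphic coordinates $y=(y',y'')\in\C^k\times\C^k$ on $Y$, centered at $\nu(x)$, in which $F=\{y''=0\}$.
The parametrized lines sending $\infty$ to $x$ are
\[
h_q(z)=[ze+q],\qquad q\in\cH\coloneqq\C^{k+1}\setminus\C e .
\]
Put $f_q=\nu\circ h_q$.
Let $\cE_q\subset f_q^*T_Y$ be the subsheaf of sections whose value at $\infty$ lies in $\{y'=0\}$.
Since $h_q$ passes through $x$, we have an exact sequence
\begin{equation}\label{eq:normal}
0\to h_q^*T_P\to f_q^*T_Y\to h_q^*Q\to0 .
\end{equation}
The bundle $h_q^*T_P$ is globally generated and $\deg f_q^*T_Y=1$.
It follows that
\[
H^1(\cE_q)=H^1(f_q^*T_Y)=H^1(h_q^*Q),\qquad\chi(\cE_q)=k+1,\qquad\chi(h_q^*Q)=0,
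\]
and that the kernel of $H^0(\cE_q)\to H^0(h_q^*Q)$ is the tangent space $T_q\cH$.

For $a\in0\times\C^k$, the polar part $az$ is an element of $\cE_q(\infty)/\cE_q$.
We denote by $\delta_q(a)\in H^1(\cE_q)$ its image under the connecting homomorphism.

\begin{lemma}\label{lem:pole}
If $H^1(\cE_q)\neq0$, then $\delta_q(a)\neq0$ for some $a\in0\times\C^k$.
\end{lemma}

\begin{proof}
The bundle $\cE_q$ has a summand of degree at most $-2$, so $H^1(\cE_q)\to H^1(\cE_q(\infty))$ is not injective.
Thus the connecting homomorphism is nonzero.
Its source is spanned by the classes $az$ and by the constants in $\C^k\times0$.
These constants are values of global sections of $h_q^*T_P$, so they map to zero.
\end{proof}

\begin{construction}[Twisted lines]\label{constr:twisted}
Fix $a\in0\times\C^k$ and $q_0\in\cH$.
Choose $R$ so large that $f_{q_0}$ sends $\{|z|\geq R/2\}$ into the coordinate chart.
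A \emph{twisted line} is a pair $(s,g)$, where $s\in\C$ is small and $g\colon\{|z|\leq R\}\to Y$ is a holomorphic disc close to $f_{q_0}$, whose expansion on $|z|=R$ has the form
\begin{equation}\label{eq:twisted}
y(g(z))=s\,a\,z+c_0+c_1z^{-1}+c_2z^{-2}+\cdots,\qquad c_0\in0\times\C^k .
\end{equation}
We write $\cD$ for the germ at $(0,f_{q_0})$ of the set of twisted lines.
\end{construction}

\begin{lemma}\label{lem:model}
Let $r=h^1(\cE_{q_0})$.
There are a holomorphic family of discs $g(q,u,s)$, with parameters $(q,u,s)\in\cH\times\C^r\times\C$ near $(q_0,0,0)$, and a holomorphic function $\kappa(q,u,s)$ with values in $H^1(\cE_{q_0})$, such that $g(q,0,0)=f_q$ and $\cD=\{\kappa=0\}$.
They have the following properties.
\begin{enumerate}[wide]
\item At $(q_0,0,0)$ we have $\partial_u\kappa=0$ and $\partial_s\kappa=\pm\delta_{q_0}(a)$.
\item The projection $\cD\to\cH\times\C$ to the variables $(q,s)$ is a finite branched covering, and $\cD\cap\{s=0\}=\{u=0,\,s=0\}$ as a set.
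\item For $q$ near $q_0$, the map $v\mapsto\partial_ug(q,0,0)v$ induces an injection of $\ker\partial_u\kappa(q,0,0)$ into $H^0(h_q^*Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the usual Kuranishi reduction.
Holomorphic discs in $Y$ which are of H\"older class $C^{1/2}$ up to the boundary form a complex Banach manifold \cite{F}.
Let $\Phi(s,g)$ consist of the positive Fourier modes of $y\circ g-saz$ on $|z|=R$, together with the $y'$-component of its constant mode.
Then $\Phi$ is a holomorphic map to a H\"older space, and $\cD=\Phi^{-1}(0)$.
The derivative $\partial_g\Phi$ at $(0,f_q)$ computes the cohomology of $\cE_q$ from the two discs bounded by $|z|=R$.
So it is Fredholm, with kernel $H^0(\cE_q)$ and cokernel $H^1(\cE_q)$.

Identify $H^1(\cE_{q_0})$ with a complement to the image of $\partial_g\Phi$ at $(0,f_{q_0})$.
By the implicit function theorem, its preimage under $\Phi$ is a complex manifold of dimension $k+r+2$, on which $s$ is a submersion.
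It contains the points $(0,f_q)$ as a submanifold, so we can choose coordinates $(q,u,s)$ in which this submanifold is $\{u=0,\,s=0\}$.
Let $\kappa$ be the restriction of $\Phi$.
Then (1) holds by construction.
Property (3) holds because the kernel of $H^0(\cE_q)\to H^0(h_q^*Q)$ is $T_q\cH$.

A twisted line with $s=0$ extends to a morphism $\PP^1\to Y$ close to $f_{q_0}$ which sends $\infty$ into $\{y'=0\}$.
Its image is contracted by $\pi$ and passes near $\nu(x)$, so it lies in $F$ and the morphism lifts to $P$.
The lift has degree one and sends $\infty$ to $x$, so the morphism is some $f_q$.
This proves the second half of (2), and shows that the projection is finite.
Every component of $\cD$ has dimension at least $k+2$, being cut out by $r$ equations.
Hence the projection is a branched covering.
\end{proof}

\begin{remark}\label{rem:symmetry}
The reduced analytic germ $\cD$ does not depend on $R$.
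Indeed, for $(s,g)$ close enough to $(0,f_{q_0})$, the series \eqref{eq:twisted} extends $g$ to any given larger disc, and restriction is inverse to this extension.
The germs for different $q_0$ therefore agree on overlaps.
For $t\in\C^*$ and $b\in\C$, the substitutions
\[
(s,g(z))\longmapsto(ts,\,g(tz)),\qquad(s,g(z))\longmapsto(s,\,g(z+b))
\]
preserve the form \eqref{eq:twisted}, the second one because $a\in0\times\C^k$.
They identify the germ at $q$ with the germs at $q/t$ and at $q+be$ respectively.
\end{remark}

\subsection{Unobstructedness of lines}\label{subsec:unobstructed}
We now measure how fast twisted lines move away from $\cH$.
In a chart of Lemma~\ref{lem:model}, let $c_{ij}(q,s)$ be the $j$-th elementary symmetric function of the values of the coordinate $u_i$ on the sheets of $\cD$.
These are holomorphic functions vanishing on $s=0$.
Put
\[
\lambda=\min\Big(1,\ \min_{i,j}\frac{\ord_s c_{ij}}{j}\Big),
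\]
a positive rational number.
By the standard bounds between the roots and the coefficients of a polynomial, near any point $(q,0,0)$ of the chart, $\lambda$ is the largest exponent such that $|u|+|s|=O(|s|^\lambda)$ on $\cD$.
The quantity $|u|+|s|$ is comparable to the distance to $\cH$, so $\lambda$ does not depend on the chart.
Since $\cH$ is connected, it does not depend on $q_0$ either.

\begin{lemma}\label{lem:leading}
Suppose that $\lambda<1$.
Then $Q|_U$ has a nonzero coherent subsheaf of nonnegative degree.
\end{lemma}

\begin{proof}
\emph{Step 1: the leading terms.}
Write $\lambda=l/m$ with positive integers $l,m$.
In a chart, substitute $s=\tau^m$ and $u=\tau^lv$ on $\cD\setminus\{s=0\}$, and take the closure in the space of $(q,v,\tau)$.
As $v$ is bounded, we obtain an analytic set of pure dimension $k+2$ which is finite over the space of $(q,\tau)$.
Its intersection $\Sigma'$ with $\{\tau=0\}$ has pure dimension $k+1$ and is finite over the $q$-space.
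By the definition of $\lambda$, a general fiber of $\Sigma'$ contains a nonzero vector.

Divide the equation $\kappa=0$ by $\tau^l$ and let $\tau\to0$.
Since $l<m$ and $\kappa(q,0,0)=0$, we get $\partial_u\kappa(q,0,0)v=0$ for all $(q,v)\in\Sigma'$.
By Lemma~\ref{lem:model}(3), each such $v$ defines a section of $h_q^*Q$, which is nonzero if $v\neq0$.

Let $W=\{q\in\cH:[q]\in U\}$, a connected open set.
For $q\in W$, let $\Sigma_q\subset Q_{[q]}$ be the finite set of values of these sections at $z=0$.
This set is independent of the chart.
To see this, consider twisted lines $(s,g)\to(0,f_q)$ with $s\neq0$, and points $q'\in\cH$ at distance $O(|s|^\lambda)$ from $(s,g)$.
Then $\Sigma_q$ is the set of limits of
\[
s^{-\lambda}\big(g(0)-f_{q'}(0)\big)\quad\text{modulo }d\nu(T_P),
\]
computed in any local coordinates on $Y$ and with any determination of $s^\lambda$.
Another choice of $q'$ changes the limit by a vector tangent to $P$.
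Thus the sets $\Sigma_q$ form a finite branched covering of $W$ inside the pullback of $Q$.

\emph{Step 2: symmetries.}
For general $q$, the line $h_q$ lies in $U$, so $h_q^*Q$ is locally free and one of our sections has a nonzero value at some point $z=b$.
By the translation in Remark~\ref{rem:symmetry}, this value belongs to $\Sigma_{q+be}$.
Hence $\Sigma_q\neq\{0\}$ for general $q$.
The dilation in Remark~\ref{rem:symmetry} preserves $g(0)$, and gives
\[
\Sigma_{tq}=t^\lambda\,\Sigma_q .
\]
Let $\sigma_j(q)\in\Sym^jQ_{[q]}$, for $j\geq1$, be the elementary symmetric functions of the sheets of the covering.
They are holomorphic on $W$ and homogeneous of degree $j\lambda$.
So $\sigma_j=0$ unless $j\lambda$ is an integer, and in that case
\[
\sigma_j\in H^0\big(U\setminus\{x\},\ \Sym^jQ\otimes\cO(j\lambda)\big).
\]
The complement of $U\setminus\{x\}$ has codimension at least two.
Therefore $\sigma_j$ extends to a section of the reflexive hull on $P$, and is algebraic.

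\emph{Step 3: the span.}
The last nonzero function $\sigma_d$ is, at a general point, the product of the nonzero elements of $\Sigma_q$.
Let $\cG\subset Q|_U$ be the saturation of the image of the contraction map
\[
\Sym^{d-1}Q^*\otimes\cO(-d\lambda)\longrightarrow Q
\]
defined by $\sigma_d$.
Then $\cG\neq0$, and its fiber at a general point $[q]$ is the linear span of $\Sigma_q$.
On a general line $\ell\subset U$ it is a subbundle of $Q$, and each $\sigma_j|_\ell$ takes values in $\Sym^j\cG\otimes\cO(j\lambda)$.

Suppose that there is a surjection $\rho\colon\cG|_\ell\to\cO(b)$ with $b\leq-1$.
The image of $\sigma_j$ under $\Sym^j\rho$ is a section of a line bundle of degree $j(b+\lambda)<0$, so it vanishes.
All elementary symmetric functions of the values of $\rho$ on $\Sigma_q$ are then zero.
So $\rho$ vanishes on $\Sigma_q$ for general $[q]\in\ell$, which is absurd because $\Sigma_q$ spans the fiber.
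Hence $\cG|_\ell$ has no summand of negative degree, and $\deg\cG\geq0$.
\end{proof}

\begin{proposition}\label{prop:immersion}
The morphism $\nu\colon P\to Y$ is an immersion with normal bundle $\cO(-1)^{\oplus k}$.
\end{proposition}

\begin{proof}
We claim that $H^1(\cE_q)=0$ for all $q\in\cH$.
Suppose that this fails at $q_0$.
By Lemma~\ref{lem:pole}, we can perform Construction~\ref{constr:twisted} with a vector $a$ such that $\delta_{q_0}(a)\neq0$.
Lemma~\ref{lem:model}(1) gives
\[
\kappa(q_0,u,s)=\pm s\,\delta_{q_0}(a)+O(|u|^2+|s|^2).
\]
Therefore $|s|=O(|u|^2)$ on $\cD\cap\{q=q_0\}$.
By Lemma~\ref{lem:model}(2), this set has points with $s\neq0$ arbitrarily close to $(q_0,0,0)$.
So $\lambda\leq1/2$, and Lemmas~\ref{lem:leading} and~\ref{lem:negative} contradict each other.
This proves the claim.

Since $\chi(h_q^*Q)=0$, both cohomology groups of $h_q^*Q$ vanish.
In particular $h_q^*Q$ has no torsion, and $h_q^*Q\cong\cO(-1)^{\oplus k}$.
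By \eqref{eq:normal}, the map $d\nu$ is injective at every point of the line $h_q$.
The lines through $x$ cover $P$, so $\nu$ is an immersion and $Q$ is a vector bundle.
Finally $Q(1)$ is trivial on every line through $x$, hence trivial by \cite[Theorem I.3.2.1]{OSS}.
\end{proof}

\subsection{The structure theorem}\label{subsec:structure}

\begin{theorem}\label{thm:flip}
Under Assumption~\ref{ass:unramified}, the exceptional locus of $\pi$ is a disjoint union of copies of $\PP^k$ with normal bundle $\cO(-1)^{\oplus k}$.
\end{theorem}

\begin{proof}
For $k=1$ the components are $(-1)$-curves, and they are disjoint because their intersection matrix is negative definite.
Let $k\geq2$, and let $\widetilde P$ be the disjoint union of the normalizations of the components.
By Proposition~\ref{prop:immersion}, the morphism $\widetilde P\to Y$ is unramified.
So the complement $\Delta$ of the diagonal in $\widetilde P\times_Y\widetilde P$ is projective.
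We have to show that $\Delta$ is empty.

Suppose first that $\Delta$ contains a curve.
Its normalization $C$ has two nonconstant morphisms $h_1,h_2$ to components $P_1,P_2$ of $\widetilde P$, with the same composite $f\colon C\to Y$.
The pullback under $h_2$ of the normal bundle $\cO(-1)^{\oplus k}$ has no sections.
Hence the map from deformations of $h_2$ to deformations of $f$ is bijective on tangent spaces and injective on obstruction spaces, so it is a local isomorphism.
Apply this to the deformations of $f$ obtained by composing $h_1$ with automorphisms of $P_1$ close to the identity.
They all lift to deformations of $h_2$, so the image of $\Delta$ in $P_1$ contains a nonempty open set.
This is impossible, since $\widetilde P\to\Exc(\pi)$ is birational.
Thus $\Delta$ is finite.

Now suppose that $(p_1,p_2)\in\Delta$.
Glue a line through $p_1$ to a line through $p_2$ at these points.
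We get a genus zero stable map to $Y$ of anticanonical degree two which does not lift to $\widetilde P$.
It lies in an irreducible component $\mathcal N$ of the space of stable maps, with $\dim\mathcal N\geq2k-1$.
All members of $\mathcal N$ map into $\Exc(\pi)$.
Those which lift to $\widetilde P$ form a closed subset, by properness of the space of stable maps to $\widetilde P$.
So a general member does not lift.
As $\Delta$ is finite, every nonconstant map $\PP^1\to\Exc(\pi)$ lifts.
A general member of $\mathcal N$ therefore consists of two lines of $\widetilde P$ glued at a pair of points in $\Delta$.
Such maps form a family of dimension $2k-2$, a contradiction.
\end{proof}

\section{Application to product decompositions}\label{sec:application}

We return to the setting of \S\ref{sec:hodge}.
We show that a non-algebraic decomposition produces a semismall contraction, and then exclude this contraction in the symplectic case and in the homotopy case.

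\subsection{The contraction attached to a non-algebraic decomposition}
Recall the Ionescu-Wi\'sniewski inequality \cite[Theorem 1.1]{W1}.
Let $\pi$ be the contraction of an extremal ray of $X$, and let $\ell$ be the minimal anticanonical degree of a contracted rational curve.
Then every irreducible component $F$ of a nontrivial fiber satisfies
\begin{equation}\label{eq:IW}
\dim\Exc(\pi)+\dim F\geq n+\ell-1 .
\end{equation}
The combination of this inequality with hard Lefschetz follows \cite{W2}.

\begin{proposition}\label{prop:wall}
Suppose that the decomposition is not algebraic.
Then there are a rational ample class $\omega$, a rational number $s>0$, and a contraction $\pi\colon X\to V$ of an extremal ray, with the following properties.
\begin{enumerate}[wide]
\item The class $L=\omega(s)$ is the pullback of an ample class on $V$.
\item The morphism $\pi$ is birational and $\dim X\times_VX=n$.
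\item It contracts a rational curve whose class $\beta$ satisfies $-K_X\cdot\beta=1$, $\omega_1\cdot\beta\neq0$ and $\omega_2\cdot\beta\neq0$.
\item If $k$ is the codimension of $\Exc(\pi)$, then every component $E$ of $\Exc(\pi)$ satisfies $\dim\pi(E)\leq n-2k$, with equality exactly when $\dim E=n-k$.
\end{enumerate}
\end{proposition}

\begin{proof}
The nef cone of $X$ is rational polyhedral.
The classes $\omega$ such that some $\omega(s)$ lies in a face of codimension at least two form a semialgebraic set of positive codimension.
Choose a rational ample class $\omega$ outside this set.
By Proposition~\ref{prop:criterion}, one of $\omega_1$, $\omega_2$ is not nef.
So for some rational $s>0$, the class $L=\omega(s)$ lies in the relative interior of a facet.
The corresponding contraction satisfies (1).

Let $Z\subset X$ be a subvariety with $j=2\dim Z-n\geq0$.
Its class is a nonzero element of $H^{n-j}(X,\R)$, so $L^j[Z]\neq0$ by Lemma~\ref{lem:lefschetz}.
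Consequently
\begin{equation}\label{eq:semismall}
\dim\pi(Z)\geq2\dim Z-n
\end{equation}
for every subvariety $Z$.
This says that $\pi$ is semismall, which is (2).

By \eqref{eq:semismall}, a component of $\Exc(\pi)$ of dimension $n-k$ has general fibers of dimension at most $k$.
By \eqref{eq:IW}, all components of nontrivial fibers have dimension at least $k+\ell-1$.
This gives $\ell=1$ and (4).
Finally, a contracted curve class $\beta$ satisfies $\omega_1\cdot\beta+s\,\omega_2\cdot\beta=0$ and $\omega\cdot\beta>0$.
So both $\omega_i\cdot\beta$ are nonzero, which gives (3).
\end{proof}

\subsection{Symplectic decompositions}
We use genus zero Gromov-Witten invariants, with curve classes taken modulo torsion.
They are invariant under symplectic deformation, agree with the algebraic invariants for projective manifolds \cite{S}, and satisfy the divisor and fundamental class axioms.
For a product of closed symplectic manifolds, the product formula \cite{HS} gives
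\begin{equation}\label{eq:product}
\langle\alpha_1\otimes\gamma_1,\alpha_2\otimes\gamma_2,\alpha_3\otimes\gamma_3\rangle_{(\beta_1,\beta_2)}
=\pm\langle\alpha_1,\alpha_2,\alpha_3\rangle_{\beta_1}\,\langle\gamma_1,\gamma_2,\gamma_3\rangle_{\beta_2}.
\end{equation}

\begin{theorem}\label{thm:symplectic}
Let $X$ be a Fano manifold with a K\"ahler form.
If $X$ is deformation equivalent to a product $(M_1,\sigma_1)\times(M_2,\sigma_2)$ of closed symplectic manifolds, then this decomposition is algebraic.
\end{theorem}

\begin{proof}
Suppose not, and take $\omega$, $\pi$ and $\beta=(\beta_1,\beta_2)$ as in Proposition~\ref{prop:wall}.
Since $-K_X\cdot\beta=1$, every curve of class $\beta$ is irreducible and reduced.
By bend-and-break, only finitely many rational curves of this class pass through two distinct points.
So the evaluation map
\[
(\ev_1,\ev_2)\colon\Mbar_{0,2}(X,\beta)\longrightarrow X\times_VX
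\]
is generically finite on each irreducible component.
The target has dimension $n$, which is also the expected dimension of the source.
Hence the source has the expected dimension, and its virtual class is its fundamental cycle.
The integral of $(\ev_1^*\omega+\ev_2^*\omega)^n$ over this cycle is positive.
It follows that $\langle\omega^i,\omega^{n-i}\rangle_\beta\neq0$ for some $i$.
By the divisor axiom,
\[
\langle\omega^i,\omega^{n-i},\omega_1\rangle_\beta=(\omega_1\cdot\beta)\,\langle\omega^i,\omega^{n-i}\rangle_\beta\neq0 .
\]
On the other hand, expand the left-hand side by \eqref{eq:product}.
Every term contains a three-point invariant of $M_2$ in class $\beta_2$ with an insertion of $1$.
We have $\beta_2\neq0$ because $\omega_2\cdot\beta\neq0$, so all the terms vanish.
This is a contradiction.
\end{proof}

\begin{corollary}
A Fano manifold which is symplectic deformation equivalent to a product of projective spaces is isomorphic to that product.
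\end{corollary}

\begin{proof}
Let the product be $\prod_i\PP^{n_i}$, with hyperplane classes $H_i$, so that $c_1(X)=\sum_i(n_i+1)H_i$.
Apply Theorem~\ref{thm:symplectic} to the $i$-th factor and the product of the others.
The proof of Proposition~\ref{prop:criterion} gives a projection $f_i\colon X\to X_i$ onto a Fano factor of dimension $n_i$, with $f_i^*H^2(X_i,\Z)=\Z H_i$.
Thus $X_i$ has index $n_i+1$, and $X_i\cong\PP^{n_i}$ by \cite{KO}, with $f_i^*\cO(1)=H_i$.
The morphism $(f_i)_i$ is finite because $c_1(X)$ is ample, and its degree is $\int_X\prod_iH_i^{n_i}=1$.
\end{proof}

\subsection{Homotopy decompositions}

\begin{theorem}\label{thm:homotopy}
Let $X$ be a Fano manifold.
Assume that $-K_X$ is globally generated, or that the irreducible components of the fibers of the small extremal contractions of $X$ are seminormal.
Then every homotopy decomposition $X\simeq M_1\times M_2$ is algebraic.
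\end{theorem}

\begin{proof}
Suppose not, and take $\omega$, $L$, $\pi$ and $k$ as in Proposition~\ref{prop:wall}.
Put $m=n-2k$, and let $E$ be a component of $\Exc(\pi)$ of dimension $n-k$.
Embed $V$ by a multiple of the ample class which pulls back to $L$, and let $Y\subset X$ be the preimage of a general linear section of codimension $m$.
By Bertini's theorem, $Y$ is a smooth projective variety of dimension $2k$.
Let $\pi'$ be the birational contraction of $Y$ given by the Stein factorization of $\pi|_Y$.

By Proposition~\ref{prop:wall}(4), the exceptional locus of $\pi'$ is a finite union of fibers of $\pi$, of dimension $k$.
By adjunction, $K_Y$ and $K_X$ agree on these fibers, so $-K_Y$ is $\pi'$-ample.
If $k\geq2$ then $\pi$ is small, and Remark~\ref{rem:assumption} shows that Assumption~\ref{ass:unramified} holds.
By Theorem~\ref{thm:flip}, the intersection $E\cap Y$ is a disjoint union of copies $F_1,\dots,F_N$ of $\PP^k$, each of self-intersection $(-1)^k$ in $Y$.

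The intersection is generically transverse, so $[E]|_Y=\sum_j[F_j]$.
The $F_j$ are irreducible components of general fibers of the irreducible variety $E$ over $\pi(E)$.
They are therefore algebraically equivalent, and have the same class $\phi\in H^{2n-2k}(X,\R)$.
With $\varepsilon=[E]$, we obtain
\[
L^m\varepsilon=c\,\phi\ \text{ with }c>0,\qquad L\phi=0,\qquad\int_X\omega^k\phi>0,\qquad\int_X\varepsilon\phi=(-1)^k .
\]
This contradicts Proposition~\ref{prop:obstruction}.
\end{proof}

\end{document}
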